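\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\HH}{\operatorname{H}}
\newcommand{\Hd}{\HH_{\mathrm{disc}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\tDiff}{\widetilde{\Diff}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\aut}{\operatorname{aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\UU}{\operatorname{U}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
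\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Optimal rational stability for diffeomorphism groups]{The optimal range of rational homological stability for diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M_g$ be the connected sum of $g$ copies of $S^d\times S^d$, with $d\geq 3$. We show that the rational homology of the classifying space of its diffeomorphism group relative to a disk is stable in degrees below $2g-2$ when $d$ is odd, and in degrees below $2g$ when $d$ is even and $g\geq 8$. Both bounds are exact for all large $g$, because cusp forms produce unstable classes in the first excluded degree.
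\end{abstract}

\maketitle

\section{Introduction}

The characteristic classes of smooth bundles with fiber
$$M_g=\#^g(S^d\times S^d)$$
are calculated by first passing to the limit $g\to\infty$, and then showing that the limit is attained in a range of degrees. This paper determines that range over the rational numbers. Let $\Diff_D(M_g)$ be the group of diffeomorphisms that are the identity near a fixed $2d$-disk $D\subset M_g$. Adding one more summand inside $D$ defines the stabilization map
\begin{equation}\label{eq:stab}
\HH_k(B\Diff_D(M_g);\QQ)\rightarrow \HH_k(B\Diff_D(M_{g+1});\QQ).
\end{equation}
The limit was found in \cite{GRW14}. If $c$ is a characteristic class of oriented $2d$-dimensional vector bundles, let $\kappa_c$ be the fiber integral of $c$ evaluated on the vertical tangent bundle. It has degree $|c|-2d$.

\begin{theorem}[Galatius, Randal-Williams]\label{thm:GRW}
For $d\geq 3$, $\lim_g\HH^*(B\Diff_D(M_g);\QQ)$ is the polynomial algebra on the classes $\kappa_c$, where $c$ runs through the monomials of degree $>2d$ in the Euler class and the Pontryagin classes $p_i$ with $d/4<i<d$.
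\end{theorem}

The first stability theorem for $d\geq 3$ is due to Berglund and Madsen \cite{BM}, who proved that \eqref{eq:stab} is an isomorphism for $k<\min(d-2,\frac12(g-5))$. Galatius and Randal-Williams \cite{GRW18} obtained the range $k\leq\frac12(g-3)$, even with integral coefficients. Building on \cite{BM20}, Krannich \cite{Krannich} proved rational stability for $k\leq g-2$ for block diffeomorphisms, and hence for diffeomorphisms when $k$ is small compared with $d$. For odd $d$, Sierra \cite{Sierra} showed that \eqref{eq:stab} is an isomorphism for
$$k<\tfrac{3d-6}{3d-5}\,g-1,$$
with $g+1$ in place of $g$ if $d=3,7$, and he suggested that the optimal slope is at least $1$. We show that it is $2$. Put
$$m(g)=\begin{cases}2g-2,& d\text{ odd},\\ 2g,& d\text{ even}.\end{cases}$$

\begin{theorem}\label{thm:main}
Let $d\geq 3$. Suppose that $g\geq 2$ if $d$ is odd and that $g\geq 8$ if $d$ is even. Then the stabilization map \eqref{eq:stab} is an isomorphism for $k<m(g)$, and it is surjective for $k\leq m(g)+1$.
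\end{theorem}

Thus $\HH^*(B\Diff_D(M_g);\QQ)$ is the polynomial algebra of Theorem \ref{thm:GRW} in degrees below $m(g)$. This range cannot be extended by a single degree.

\begin{theorem}\label{thm:sharp}
Let $d\geq 3$. The map \eqref{eq:stab} is not injective for $k=m(g)$ in the following cases:
\begin{enumerate}
\item[(i)] $d$ is odd and $\SL_2(\ZZ)$ has a non-zero cusp form of weight $2g$; that is, $g=6$ or $g\geq 8$.
\item[(ii)] $d$ is even and $\Sp_4(\ZZ)$ has a non-zero Siegel cusp form of weight $g$; by \cite{Igusa} this holds for all even $g\geq 10$ and for all $g\geq 38$.
\end{enumerate}
\end{theorem}

\begin{remark}
For even $d$ some lower bound on $g$ is needed in Theorem \ref{thm:main}. The statement is false with $3$ in place of $8$, as we explain at the end of Section \ref{sec:4}.
\end{remark}

The proofs use the fibration
\begin{equation}\label{eq:fib}
B\Tor_g\rightarrow B\Diff_D(M_g)\rightarrow B\Gamma_g,
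\end{equation}
where the Torelli group $\Tor_g$ is the kernel, and the arithmetic group $\Gamma_g$ is the image, of the action on $\HH_d(M_g;\ZZ)$. Kupers and Randal-Williams \cite{KRW} proved that the rational homology groups of the fiber are algebraic representations of $\Gamma_g$. As in \cite{Krannich}, we combine a vanishing theorem for the base with classical invariant theory. Both have to be made to work in degrees up to $m(g)$.

For the base, Borel's theorem \cite{Borel}, in the form given by Li and Sun \cite{LS}, stops at degree $g$. This is where the real groups $\Sp_{2g}(\RR)$ and $\OO_{g,g}(\RR)$ start to have infinite-dimensional unitary representations with cohomology. In Section \ref{sec:2} we show that the representations which could disturb stability below degree $m(g)$ do not occur for the particular lattices $\Gamma_g$. Their Fourier coefficients are degenerate, and a degenerate coefficient is fixed by an element of $\Gamma_g$ that would have to change its sign. Franke's filtration then controls the Eisenstein cohomology. For $\Sp_{2g}(\ZZ)$ the discrete spectrum can also be read off from Arthur's classification, see \cite{CPT}, and the link between degree $2g-2$ and modular forms of weight $2g$ is familiar from Noether--Lefschetz cycles, see \cite{GGI}. We need the theta subgroup and $\OO_{g,g}(\ZZ)$ as well, and we make no use of Arthur's work.

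For the fiber, Section \ref{sec:3} shows that the coinvariants of $\HH_*(B\Tor_g;\QQ)$ are stable in the same range. Following \cite{Weiss21,Kupers,KRW,KRW2}, we approach the homotopy groups of $\Diff_D(M_g)$ through embedding calculus. The homotopy groups of the layers were calculated in \cite{KRW2}. We add their behavior under stabilization and a bound on the representations that survive. Section \ref{sec:4} puts the two parts together.

\section{Low degree cohomology of arithmetic groups}\label{sec:2}

Write $H_\ZZ=\HH_d(M_g;\ZZ)$, $H=H_\ZZ\otimes\QQ$ and $m=m(g)$. The intersection form has a hyperbolic basis $e_1,f_1,\ldots,e_g,f_g$. Its isometry group $G=G_g$ is $\Sp_{2g}$ for odd $d$ (the \emph{symplectic case}) and $\OO_{g,g}$ for even $d$ (the \emph{orthogonal case}). By \cite{Kreck}, the group $\Gamma=\Gamma_g$ is all of $G(\ZZ)$ if $d$ is even or $d=3,7$. Otherwise it is the theta subgroup, the stabilizer of the quadratic form $\sum x_iy_i$ modulo $2$. It is always a Zariski dense congruence subgroup, and it contains the group $\GL_g(\ZZ)$ that acts on the $e_i$ and dually on the $f_i$.

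For a partition $\lambda$, let $V_\lambda\subset H^{\otimes|\lambda|}$ be the image of the traceless tensors under a Young symmetrizer. The non-zero $V_\lambda$ are self-dual and form a complete list, without repetitions, of the irreducible algebraic representations of $G$ \cite{Weyl}. We say that a representation has \emph{size} $\leq w$ if all its constituents $V_\lambda$ have $|\lambda|\leq w$. For example, $H^{\otimes w}$ has size $\leq w$. In the orthogonal case we call $V_\lambda\otimes\det$ \emph{exceptional} if $\lambda$ has at most two rows. Tensoring with $\det$ replaces a first column of length $\ell$ by one of length $2g-\ell$, so an exceptional representation is of the form $V_\nu$ with $|\nu|\geq 2g-2$.

The goal of this section is the following theorem.

\begin{theorem}\label{thm:arith}
Let $g$ be as in Theorem \ref{thm:main} and let $g'>g$.
\begin{enumerate}
\item[(i)] Let $V$ be a non-trivial irreducible algebraic representation. Then $\HH^p(\Gamma_g;V)=0$ for $p<m$ if $V$ is not exceptional, and for $p<2g-3$ if it is.
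\item[(ii)] $\HH^p(\Gamma_{g'};\QQ)\to\HH^p(\Gamma_g;\QQ)$ is bijective for $p<m$ and injective for $p=m$.
\item[(iii)] For $g$ as in Theorem \ref{thm:sharp}, this map is not surjective for $p=m$.
\end{enumerate}
\end{theorem}

In the rest of the section coefficients and Lie algebras are complexified, and $G$ also denotes the group of real points.

\subsection{Cohomological representations}
Let $K$ be the maximal compact subgroup $\UU(g)$ or $\OO(g)\times\OO(g)$, and let $\fg=\fk\oplus\fp$ be the Cartan decomposition. Under $K$ we have $H_\CC=H_+\oplus H_-$, and $\fp$ is $\Sym^2H_+\oplus\Sym^2H_-$ or $H_+\otimes H_-$, respectively. For an irreducible algebraic representation $V$, put
$$\Hd^p(\Gamma;V)=\bigoplus_\pi \HH^p(\fg,K;\pi\otimes V),$$
where $\pi$ runs through the irreducible summands, with multiplicities, of the discrete spectrum of $L^2(\Gamma\backslash G)$. By \cite[II.3.1]{BW},
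\begin{equation}\label{eq:kuga}
\HH^p(\fg,K;\pi\otimes V)=\Hom_K(\Lambda^p\fp\otimes V,\pi)
\end{equation}
if the Casimir operator has the same eigenvalue on $\pi$ and $V$, and the left side is zero otherwise.

Since $\Gamma$ meets every component of $G$, the only finite-dimensional $\pi$ is the trivial one. It contributes only if $\dim V=1$. For trivial $V$ it contributes $(\Lambda^*\fp)^K$. This is the ring generated by the Chern, respectively Pontryagin, classes of $H_+$ on the compact dual of $G/K$, and it is independent of $g$ in degrees $\leq 2g+1$. For $V=\det$ it contributes nothing below degree $2g-1$. Indeed, in the decomposition into Schur functors
\begin{equation}\label{eq:cauchy}
\Lambda^p(H_+\otimes H_-)=\bigoplus_{|\nu|=p}S_\nu H_+\otimes S_{\nu^t}H_-
\end{equation}
the character $\det\otimes\det$ can occur only if $\nu$ has $g$ rows and $g$ columns.

The other contributions are described in \cite{VZ}. An element $x$ of $\sqrt{-1}\operatorname{Lie}(K)$ defines a parabolic subalgebra $\fq=\fl\oplus\fu$, where $\fl$ is the kernel and $\fu$ is the sum of the positive eigenspaces of $\operatorname{ad}x$. Put $R=\dim(\fu\cap\fp)$.

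\begin{theorem}[Vogan, Zuckerman]\label{thm:VZ}
Let $\pi$ be an infinite-dimensional irreducible unitary representation with $\HH^p(\fg,K;\pi\otimes V)\neq0$. Then there are $x\neq 0$ and a $G^0$-constituent $V_0$ of $V$ such that $V_0^{\fu}$ is a line, with character $\lambda$ say, and such that $\pi|_{G^0}$ is a sum of conjugates of the module $A_\fq(\lambda)$. Moreover $p\geq R$. If $\tau$ is the weight of the line $\Lambda^R(\fu\cap\fp)\otimes V_0^\fu$, then the highest weight of any $K^0$-type of $A_\fq(\lambda)$ is $\tau$ plus a sum of weights of $\fu\cap\fp$, and $\tau$ is the only one of them that occurs in $\Lambda^*\fp\otimes V_0$.
\end{theorem}

Let $E=E_+\oplus E_-\subset H_+\oplus H_-$ be the sum of the positive eigenspaces of $x$. Put $a=\dim E_+$, $b=\dim E_-$ and $r=a+b$, so that $1\leq r\leq g$. The centralizer of $x$ lies in $\UU(a,b)\times\Sp_{2g-2r}(\RR)$ or in $\UU(a,b)\times\OO(g-2a,g-2b)$. Since $2R=\dim\fp-\dim(\fl\cap\fp)$, we obtain
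\begin{equation}\label{eq:R}
R\geq rg-\tfrac12r(r-1)-ab\qquad\text{or}\qquad R\geq rg-3ab,
\end{equation}
respectively. In both cases $R\geq\varphi(r)$, where
$$\varphi(r)=\begin{cases}rg-\frac34r^2+\frac12r&\text{in the symplectic case,}\\ rg-\frac34r^2-\frac14&\text{in the orthogonal case.}\end{cases}$$
The function $\varphi$ is concave, so the following bounds need only be checked at the endpoints. In the symplectic case
\begin{equation}\label{eq:phisp}
\varphi(r)>g-1\quad(1\leq r\leq g),\qquad \varphi(r)>2g-3\quad(2\leq r\leq g).
\end{equation}
In the orthogonal case $\varphi(2)>2g-4$, and
\begin{equation}\label{eq:phio}
\varphi(r)\geq g-1\quad(1\leq r\leq g,\ g\geq3),\qquad \varphi(r)>2g-1\quad(3\leq r\leq g,\ g\geq 8).
\end{equation}
The last bound also holds for $g=7$ and $3\leq r\leq 6$.

\subsection{Singular automorphic forms}
Let $\fn$ be the abelian nilradical of the stabilizer of $\langle e_1,\ldots,e_g\rangle$. Its dual is the space of symmetric, respectively alternating, $g\times g$ matrices. So the enveloping algebra $\Sym(\fn)$ consists of polynomial functions on such matrices. The next lemma is an instance of the known relation between associated varieties and Howe's notion of rank, cf.\ \cite{He}.

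\begin{lemma}\label{lem:ann}
Let $\pi$ be as in Theorem \ref{thm:VZ}. If a homogeneous element $z\in\Sym(\fn)$ vanishes on all matrices of rank $\leq 2r$, then it annihilates the space $\pi^\infty$ of smooth vectors.
\end{lemma}

\begin{proof}
The module $A_\fq(\lambda)$ is cohomologically induced from a character, so it is killed by the annihilator of the corresponding generalized Verma module. Hence the associated variety of the annihilator of $\pi$ lies in $G(\CC)\cdot\fu$, see \cite{BB}. An element of $\fu$ maps $E^\perp$ into $E$, so it has rank $\leq 2r$ on $H_\CC$. The projection $\fg\cong\fg^*\to\fn^*$ picks out a corner of a matrix. Therefore $z$ vanishes on the associated variety, and some power $z^j$ is the symbol of an element of the annihilator. Grade $\fg=\fn^-\oplus\mathfrak{gl}_g\oplus\fn$ by $-1,0,1$. The annihilator is a graded ideal, and the component of our element in degree $j\deg z$ is $z^j$ itself. So $z^j$ acts as zero, and by the spectral theorem so does $z$.
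\end{proof}

In the symplectic case we can now use a classical argument from the theory of singular modular forms, cf.\ \cite{Freitag}.

\begin{proposition}\label{prop:discsp}
In the symplectic case, no infinite-dimensional $\pi$ contributes to $\Hd^p(\Gamma;V)$ for $p<2g-2$.
\end{proposition}

\begin{proof}
Suppose that $\pi$ contributes. By \eqref{eq:phisp} we have $r=1$ and $g\leq p\leq 2g-3$, so $g\geq3$. After complex conjugation we may assume that $E\subset H_+$. Then $\fu\cap\fp=E\cdot H_+\subset\Sym^2H_+$, and Theorem \ref{thm:VZ} shows that $\pi$ is a lowest weight module whose lowest $K$-type is $\varrho=\Sym^k\otimes\det$ for some $k$. So there is a non-zero holomorphic Siegel modular form $\sum_Tc(T)e^{2\pi i\tr(TZ)}$ of weight $\varrho$ for $\Gamma$. Since $\GL_g(\ZZ)\subset\Gamma$,
$$c(ATA^t)=\varrho(A)c(T)\qquad\text{for }A\in\GL_g(\ZZ).$$
Lemma \ref{lem:ann}, applied to the determinant, shows that $c(T)=0$ unless $T$ is singular. If $T$ is singular, we may assume that its last row and column are zero. Then $c(T)$ is fixed by all integral matrices $A=\left(\begin{smallmatrix}I&u\\0&\pm1\end{smallmatrix}\right)$. Invariance under the unipotent ones forces $c(T)\in\Sym^k(\CC^{g-1})\otimes\det$. On this subspace $\operatorname{diag}(1,\ldots,1,-1)$ acts by $-1$. So all coefficients vanish, a contradiction.
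\end{proof}

In the orthogonal case there are no holomorphic forms, and we use Li's classification of representations of low rank instead. The \emph{rank} of an irreducible unitary representation of $\OO_{g,g}(\RR)$ is the largest $2n$ such that the $2n\times2n$ Pfaffians in $\Sym(\fn)$ act non-trivially. Let $G$ act linearly on the Schwartz space $\cS(H_\RR^n)$.

\begin{theorem}[Li \cite{Li1,Li2}]\label{thm:Li}
An irreducible unitary representation $\pi$ of $\OO_{g,g}(\RR)$ of rank $2n<g-1$ is the twist, by a character $\eta$, of the theta lift of a unitary representation of $\Sp_{2n}(\RR)$. In particular, there is a continuous equivariant map $\cS(H_\RR^n)\otimes\eta\to\pi^\infty$ with dense image.
\end{theorem}

\begin{lemma}\label{lem:sign}
If in addition $\pi$ occurs in the discrete spectrum of $\Gamma=\OO_{g,g}(\ZZ)$, and $n\geq1$ and $g>3n$, then $\eta$ is trivial.
\end{lemma}

\begin{proof}
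Write $H_\RR=X\oplus W\oplus X^*$ with $X=\langle e_1,\ldots,e_{2n}\rangle$ and $X^*=\langle f_1,\ldots,f_{2n}\rangle$. Let $U$ be the unipotent radical of the stabilizer of $X$, and let $Z=\Lambda^2X$ be its center. Each integral alternating form $T$ on $X$ defines a character $\psi_T$ of $(Z\cap\Gamma)\backslash Z$ and a functional
$$c_T(f)=\int_{(Z\cap\Gamma)\backslash Z}f(z)\psi_T(z)^{-1}dz,\qquad f\in\pi^\infty.$$
It is invariant under $U\cap\Gamma$ and under $\OO(W_\ZZ)$, because these groups centralize $Z$.

We claim that $c_T\neq0$ for some non-degenerate $T$. Let $\Pf\in\Sym^n(\Lambda^2X)$ be the Pfaffian. If the claim fails, then Fourier expansion along $Z$ gives $(\Pf f)(1)=0$ for all $f\in\pi^\infty$. Evaluation at $1$ is $\Gamma$-invariant, so the same holds for all $\Gamma$-conjugates of $\Pf$, and then for all $G$-conjugates by Zariski density. This says that $\Pf f$ vanishes identically, which contradicts the definition of $n$.

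Fix such a $T$ and pull $c_T$ back to a non-zero distribution $\delta$ on $H_\RR^n$. Let $Y=\RR^n\oplus\RR^n$, with its standard symplectic form $J$. The Fourier transform in the variables $X^n$ gives the mixed model of the Weil representation, on Schwartz functions of
$$(y,w)\in\Hom(X,Y)\times\Hom(\RR^n,W).$$
In this model $\OO(W)\ltimes U$ acts separately for each $y=(y_1,y_2)$. The group $\OO(W)$ acts linearly on $w$, and $Z$ acts by the character $\psi_{y^*J}$. If $u\in\Hom(W,X)$ satisfies $y_1u=0$, then $\exp(u)\in U$ acts as multiplication by $e^{2\pi i\tr(y_2uw)}$.

The distribution $\delta$ is killed by the entries of $y^*J-T$. Since $\Omega=\{y\mid y^*J=T\}$ is a regular level set, $\delta$ factors through restriction to $\Omega\times W^n$. The group $\Sp(Y)$ acts simply transitively on $\Omega$, and its action $\omega$ in the Weil representation commutes with that of $G$. Choose a rational point $y\in\Omega$. Sending a Schwartz function $\phi$ to the function $h\mapsto(\omega(h)\phi)(y,-)$ turns $\delta$ into a non-zero functional on $C_c^\infty(\Sp(Y))\mathbin{\widehat\otimes}\cS(W^n)$. Here $\OO(W)\ltimes U$ acts on the second factor only, by the formulas for the chosen $y$. Fixing a suitable element of the first factor, we get a non-zero distribution $\delta_0$ on $W^n$ that is invariant under $U\cap\Gamma$ and transforms under $\OO(W_\ZZ)$ by $\eta$.

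The elements $\exp(u)\in\Gamma$ with $y_1u=0$ act through a full lattice of rational characters of $W^n$. Hence $\delta_0$ is a sum of point masses at rational points. Let $w=(w_1,\ldots,w_n)$ carry a non-zero mass. Then $\eta$ is trivial on the stabilizer of $w$ in $\OO(W_\ZZ)$. By Eichler's criterion, a vector in a sum of at least two hyperbolic planes over $\ZZ$ can be moved into the first plane by an isometry. The lattice $W_\ZZ$ is a sum of $g-2n\geq n+1$ planes. Applying the criterion $n$ times, we find a hyperbolic plane in $W_\ZZ$ that is orthogonal to all the $w_i$. So the stabilizer contains a copy of $\OO_{1,1}(\ZZ)$. This group meets all four components of $G$, and therefore $\eta=1$.
\end{proof}

\begin{proposition}\label{prop:disco}
In the orthogonal case let $g\geq7$, and suppose that an infinite-dimensional $\pi$ contributes to $\Hd^p(\Gamma;V)$. Then $p\geq2g-3$, and $p\geq2g$ unless $V$ is exceptional.
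\end{proposition}

\begin{proof}
Assume that $p<2g$. We have $a,b\leq g/2$, so $r\leq6$ if $g=7$. By \eqref{eq:R} and \eqref{eq:phio}, the pair $(a,b)$ is $(1,0)$, $(0,1)$ or $(1,1)$. Since $V_0^\fu$ is a line, $V=V_\lambda\otimes\det^\varepsilon$, where $\lambda$ has at most $r\leq 2$ rows and $\varepsilon\in\{0,1\}$. In particular $V_0=V$.

Write $H_\pm=E_\pm\oplus W_\pm\oplus\overline{E}_\pm$, and let $K_1=\OO(g-2a)\times\OO(g-2b)$ be the subgroup of $K$ that acts on $W_+\oplus W_-$ only. By \eqref{eq:kuga} and Theorem \ref{thm:VZ}, some $K$-map $\Lambda^p\fp\otimes V\to\pi$ is non-zero on a highest weight vector $v$ of weight $\tau$. Since $\tau(x)$ is the largest eigenvalue of $x$ on $\Lambda^*\fp\otimes V$, the vector $v$ lies in the $K_1$-module
\begin{equation}\label{eq:top}
\Lambda^R(\fu\cap\fp)\otimes V^\fu\otimes\Lambda^{p-R}(\fl\cap\fp).
\end{equation}

By Lemma \ref{lem:ann}, $\pi$ has rank $2n$ with $n=1$ or $2$. By Lemma \ref{lem:sign}, its $K$-types occur in $\cS(H_\RR^n)$, hence in the polynomials on $H_+^n\oplus H_-^n$. So they are tensor products of two spaces of traceless tensors, for partitions $\alpha$ and $\beta$ with at most two rows. Since $g>4$, such a $K$-type is irreducible under $K^0$, with highest weight $(\alpha,\beta)$. If this weight is $\tau$, then the highest weight vector lies in $E_+^{\otimes|\alpha|}\otimes E_-^{\otimes|\beta|}$ and is fixed by $K_1$. Thus the image of $v$ is fixed by $K_1$, and so \eqref{eq:top} contains a non-zero $K_1$-invariant.

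Up to trivial $K_1$-modules,
$$\fu\cap\fp=(E_+\otimes W_-)\oplus(W_+\otimes E_-),\qquad \fl\cap\fp=W_+\otimes W_-,$$
and $K_1$ acts on $V^\fu$ by $\det^\varepsilon$. Hence the character $\det(W_+)^{b+\varepsilon}\det(W_-)^{a+\varepsilon}$ occurs in $\Lambda^i(W_+\otimes W_-)$ for some $i\leq p-R$. An odd power of $\det(W_\pm)$ requires $i\geq\dim W_\pm$.

If $(a,b)=(1,0)$, then $R=g$, $\dim W_+=g-2$ and $\dim W_-=g$. So $p\geq2g$ for $\varepsilon=0$, and $p\geq2g-2$ for $\varepsilon=1$. The case $(0,1)$ is symmetric. If $(a,b)=(1,1)$, then $p\geq R\geq2g-3$, and for $\varepsilon=0$ we get $p\geq R+g-2\geq2g$.
\end{proof}

\subsection{Franke's filtration}
We next compare $\Hd^*$ with the cohomology of $\Gamma$. For the moment replace $\OO_{g,g}$ by $\SO_{g,g}$. Let $V$ have highest weight $\lambda$, and let $\rho$ be half the sum of the positive roots. Let $P$ be a proper rational parabolic subgroup, with nilradical $\fn_P$ and Levi quotient $L$, and let $\Gamma_L$ be the image of $\Gamma\cap P$ in $L$. Kostant's theorem \cite[III.3.1]{BW} says that
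$$\HH^*(\fn_P;V)=\bigoplus_\mu F_\mu,$$
where $\mu$ runs through the Weyl conjugates of $\lambda+\rho$ that are dominant for $L$. The irreducible $L$-module $F_\mu$ has highest weight $\mu-\rho$. It lies in degree $\ell(\mu)$, the number of roots $\alpha$ of $\fn_P$ with $\langle\mu,\alpha\rangle<0$. Its highest weight vector is the wedge of the duals of these root vectors, tensored with an extremal vector of $V$. Call $\mu$ \emph{negative} if its projection to the center of $L$ pairs non-positively with all roots of $\fn_P$.

\begin{theorem}[Franke]\label{thm:franke}
Suppose that $\Hd^{p-\ell(\mu)}(\Gamma_L;F_\mu)=0$ for all proper $P$, all negative $\mu$ and all $p<p_0$, where the discrete spectrum of $L$ is taken modulo the identity component of its split center. Then $\Hd^p(\Gamma;V)\to\HH^p(\Gamma;V)$ is bijective for $p<p_0$ and injective for $p=p_0$.
\end{theorem}

This is contained in \cite[Theorems 14, 18 and 19]{Franke}. The cohomology of $\Gamma$ is computed by automorphic forms. Their quotient by the square integrable ones has a finite filtration, and the cohomology of each graded piece is a summand of a sum of the groups in the hypothesis. The description of the filtration in \cite[Section 3]{LS} involves only constant terms and Eisenstein series, so it is equivariant for the reflection $e_g\leftrightarrow f_g$. Taking invariants, we may use the theorem for $\OO_{g,g}(\ZZ)$. A Levi factor $\SO_{h,h}$ with $h\geq2$ is then replaced by $\OO_{h,h}$, with its natural action on $\HH^*(\fn_P;V)$.

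\begin{proposition}\label{prop:eis}
For $g$ as in Theorem \ref{thm:main}, the hypothesis of Theorem \ref{thm:franke} holds with $p_0=m$ if $V$ is not exceptional, and with $p_0=2g-3$ if it is.
\end{proposition}

\begin{proof}
Suppose that $\mu$ is negative and $\Hd^{p-\ell(\mu)}(\Gamma_L;F_\mu)\neq0$. The group $P$ is the stabilizer of a flag of $t$ non-zero isotropic subspaces. In the orthogonal case we may assume that the flag does not contain subspaces of both dimensions $g-1$ and $g$. Let $r$ be the dimension of the largest subspace and put $h=g-r$. Then $L$ is the product of $t$ general linear blocks, of total rank $r$, and the group of genus $h$. We use coordinates $\epsilon_1,\ldots,\epsilon_g$ adapted to the flag.

We first show that
\begin{equation}\label{eq:length}
\ell(\mu)\geq\varphi(r),
\end{equation}
by refining the usual estimate $\ell(\mu)\geq\frac12\dim\fn_P$, cf.\ \cite{LSch}. Let $i\mapsto i^*$ reverse the order within each general linear block. The module $F_\mu$ is self-dual on the special linear group of each block \cite[II.6.12]{BW}. So $\mu_i+\mu_{i^*}$ has a constant value $c_j$ on the $j$th block, and negativity gives $c_1\leq\ldots\leq c_t\leq0$. Define an involution $\alpha\mapsto\alpha^*$ of the roots of $\fn_P$ by $\epsilon_i\mapsto\epsilon_{i^*}$ for $i\leq r$ and $\epsilon_i\mapsto-\epsilon_i$ for $i>r$. Then $\langle\mu,\alpha+\alpha^*\rangle\leq0$. Since $\mu$ is regular, every orbit contains a root on which $\mu$ is negative. Hence $2\ell(\mu)$ is at least $\dim\fn_P$ plus the number of fixed roots. In the orthogonal case
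$$\dim\fn_P\geq2rh+\tfrac12r(r-1)+(t-1),$$
and there are at least $\frac12(r-t)$ fixed roots $\epsilon_i+\epsilon_{i^*}$. In the symplectic case $\dim\fn_P\geq2rh+\frac12r(r+1)$, and there are at least $\frac12r$ fixed roots. This proves \eqref{eq:length}.

Consider the symplectic case. If $r\geq2$, then $p\geq2g-2$ by \eqref{eq:phisp}. Let $r=1$, so that $\ell(\mu)\geq g$. If $\Sp_{2h}$ acts non-trivially on $F_\mu$, then Theorem \ref{thm:VZ} and \eqref{eq:phisp} in genus $h$ give $p-\ell(\mu)\geq g-1$. If it acts trivially, then $\mu=(\mu_1,g-1,\ldots,1)$ with $\mu_1\leq-g$, and $\ell(\mu)=2g-1$. So $p\geq m$ in all cases.

Consider the orthogonal case. If $r\geq3$, then $p\geq2g$ by \eqref{eq:phio}. Let $r\leq2$, and let $V'$ be the irreducible representation of $\OO_{h,h}$ determined by $F_\mu$. By the K\"unneth formula, $\Hd^i(\OO_{h,h}(\ZZ);V')\neq0$ for some $i\leq p-\ell(\mu)$.

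Suppose first that $V'$ is non-trivial. The trivial unitary representation then contributes only for $i\geq2h-1$. If $r=1$, then $h\geq7$, and Proposition \ref{prop:disco} gives $p\geq(g-1)+(2h-3)\geq2g$. If $r=2$, then \eqref{eq:phio} in genus $h$ gives $p\geq(2g-3)+(h-1)\geq2g$.

Suppose finally that $V'$ is trivial. Then $\mu$ ends in $(h-1,\ldots,1,0)$. Hence $V=V_\lambda\otimes\det^\varepsilon$ where $\lambda$ has at most $r$ rows, and $|\mu_i|\geq h$ for $i\leq r$. Let $n\geq1$ be the number of negative $\mu_i$. For $i\leq r<k$, the weight $\mu$ is negative on $\epsilon_i\pm\epsilon_k$ exactly when $\mu_i<0$. So $\ell(\mu)\geq2hn$, and the reflection $e_g\leftrightarrow f_g$ multiplies Kostant's highest weight vector by $(-1)^{n+\varepsilon}$. As $V'$ is trivial, $n\equiv\varepsilon$ modulo $2$. If $\varepsilon=0$, this forces $n=r=2$ and $p\geq4(g-2)\geq2g$. If $\varepsilon=1$, then $V$ is exceptional, and $\ell(\mu)\geq2g-2$ for $r=1$, while $\ell(\mu)\geq2g-3$ for $r=2$.
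\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arith}(i) and (ii)]
By Propositions \ref{prop:discsp}, \ref{prop:disco} and \ref{prop:eis}, in the stated ranges $\HH^p(\Gamma;V)$ is the contribution of the trivial unitary representation. This gives (i). For trivial $V$ we find that $(\Lambda^p\fp)^K\to\HH^p(\Gamma;\CC)$ is bijective for $p<m$ and injective for $p=m$. Its source is independent of the genus in these degrees, and $m<m(g')$. This gives (ii).
\end{proof}

\subsection{Unstable classes}
Let $Y$ be the split four-dimensional quadratic space in the symplectic case, and the four-dimensional symplectic space in the orthogonal case. Give it the standard unimodular lattice $Y_\ZZ$, and let $G_Y$ be its isometry group. The Weil representation of the dual pair $(G_Y,G)$ is realized on Schwartz functions on $Y^g$, with $G_Y$ acting linearly.

\begin{theorem}[Li \cite{Li1,Li3}]\label{thm:Li3}
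Let $g\geq6$, and let $\sigma=\bigotimes_v\sigma_v$ be an irreducible summand of the ad\`elic discrete spectrum of $G_Y$. Then the local theta lifts $\theta(\sigma_v)$ are non-zero, irreducible and unitary, and $\bigotimes_v\theta(\sigma_v)$ occurs in the ad\`elic discrete spectrum of $G$.
\end{theorem}

Here $\sigma$ need not be cuspidal. See \cite{GI,CZ} for accounts of Li's theory.

\begin{proof}[Proof of Theorem \ref{thm:arith}(iii)]
Let $f$ be a cusp form as in Theorem \ref{thm:sharp}. In the orthogonal case it is a square integrable function on $G_Y(\ZZ)\backslash G_Y(\RR)$. In the symplectic case this quotient is $(\SL_2(\ZZ)\backslash\SL_2(\RR))^2$, and we take the function $f\otimes1$. In either case let $\sigma_\infty$ be the irreducible representation that the function generates. It is the archimedean component of some $\sigma$ as in Theorem \ref{thm:Li3} for which each $\sigma_p$ has a non-zero vector fixed by $G_Y(\ZZ_p)$.

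In Li's construction \cite{Li1}, $\theta(\sigma_p)$ is spanned by the vector-valued functions
$$y\mapsto\int_{G_Y(\QQ_p)}\phi(h^{-1}y)\,\sigma_p^\vee(h)v\,dh$$
on the set of $g$-tuples $y$ that span $Y_{\QQ_p}$. Take $v\neq0$ fixed by $G_Y(\ZZ_p)$, and let $\phi$ be the characteristic function of $Y_{\ZZ_p}^g$, which is fixed by $G(\ZZ_p)$. On the open set of tuples that generate $Y_{\ZZ_p}$, the integral is a non-zero multiple of $v$. So $\theta(\sigma_p)$ has a non-zero vector fixed by $G(\ZZ_p)$. It follows that $\pi=\theta(\sigma_\infty)$ occurs discretely in $L^2(G(\ZZ)\backslash G)\subset L^2(\Gamma\backslash G)$.

The infinitesimal character of $\sigma_\infty$ is $(g,g-1)$ in the symplectic case and $(g-1,g-2)$ in the orthogonal case. The theta lift appends $(g-2,\ldots,1)$, respectively $(g-3,\ldots,0)$ \cite{Przebinda}. So $\pi$ has the infinitesimal character of the trivial representation. Next we use Howe's correspondence between $K$-types of minimal degree \cite{Howe}. In the symplectic case the type of minimal degree in $\sigma_\infty$ is the representation of $\OO(2)\times\OO(2)$ with weights $(\pm g,\pm g)$. It corresponds to the $\UU(g)$-type $(g,0,\ldots,0,-g)$. This is the weight of $\Lambda^R(\fu\cap\fp)$ for $x=(1,0,\ldots,0,-1)$, where $R=2g-2$, so this type occurs in $\Lambda^{2g-2}\fp$. In the orthogonal case the type of minimal degree is the character $\det^g$ of $\UU(2)$. Up to interchanging $H_+$ and $H_-$, it corresponds to the traceless tensors in $S_{(g,g)}H_+$, with the second factor of $K$ acting trivially. This type occurs in the summand $\nu=(g,g)$ of \eqref{eq:cauchy}, so it occurs in $\Lambda^{2g}\fp$.

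By \eqref{eq:kuga}, the non-trivial representation $\pi$ contributes to $\Hd^m(\Gamma;\CC)$. This group injects into $\HH^m(\Gamma;\CC)$ by Proposition \ref{prop:eis}, whereas the image of $\HH^m(\Gamma_{g'};\CC)$ is only the contribution of the trivial representation.
\end{proof}

\section{Embedding calculus and Torelli groups}\label{sec:3}

In this section $g$ is as in Theorem \ref{thm:main}, $m=m(g)$, and we fix $g'\geq m+3$. A prime marks the object of genus $g'$, and homology has rational coefficients. We write $N=N_g=M_g\setminus\operatorname{int}D$, so that $\Diff_D(M_g)=\Diff_\partial(N)$. The space $B\Tor_g$ is nilpotent and of finite type, and its homology groups are algebraic representations of $\Gamma$ \cite{Kupers,KRW}. We prove the following.

\begin{theorem}\label{thm:torelli}
For $q\leq m$ the representation $\HH_q(B\Tor_g)$ has size $\leq2q$. The map of coinvariants
$$\HH_q(B\Tor_g)_G\rightarrow\HH_q(B\Tor_{g'})_{G'}$$
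is bijective for $q<m$ and surjective for $q=m$.
\end{theorem}

\subsection{Pairs of representations}
A \emph{pair} is a $G$-equivariant linear map $A\to A'$ from an algebraic representation of $G$ to an algebraic representation of $G'$. We denote it simply by $A$. Pairs form an abelian category with an exact tensor product, and the inclusions $H\subset H'$ and $V_\lambda\subset V'_\lambda$ are pairs. Define linear maps
$$[A]\colon A_G\rightarrow A'_{G'},\qquad [A]_\lambda=[A\otimes V_\lambda].$$
They are exact functors of $A$, since the groups are reductive. The source and target of $[A]_\lambda$ are the multiplicity spaces of $V_\lambda$ in $A$ and of $V'_\lambda$ in $A'$. We regard a linear map as a pair with trivial actions. Put $\beta=2g+1$ in the symplectic case and $\beta=4g+1$ in the orthogonal case. Thus $\beta$ is odd and $\beta\geq m+3$.

\begin{lemma}\label{lem:pairs}
\begin{enumerate}
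\item[(i)] $[H^{\otimes k}\otimes V_{\lambda^1}\otimes\ldots\otimes V_{\lambda^t}]$ is bijective if $k+\sum|\lambda^i|\leq\beta$.
\item[(ii)] Every pair $A$ has a finite filtration with associated graded $\bigoplus_\lambda V_\lambda\otimes[A]_\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By the fundamental theorems of invariant theory \cite{Weyl}, the invariant linear forms on $H^{\otimes k}$ are spanned by the complete contractions, and these are linearly independent for $k\leq\beta$. So $[H^{\otimes k}]$ is bijective for $k\leq\beta$. The general pair in (i) is cut out of a tensor power by contractions and idempotents. It is therefore the kernel of a map of pairs between sums of tensor powers with exponents $\leq\beta$, and we conclude by exactness.

(ii) The restriction of $V'_\lambda$ to $G$ is the sum of $V_\lambda$ and a representation of size $<|\lambda|$. Hence the isotypic components with $|\lambda|\geq w$ form a subpair of $A$. In the associated graded, the $\lambda$-component of $A$ maps to the $\lambda$-component of $A'$ by the inclusion $V_\lambda\subset V'_\lambda$ tensored with a linear map. This linear map is $[A]_\lambda$, because the invariant bilinear form on $V'_\lambda$ restricts to that on $V_\lambda$.
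\end{proof}

Homotopy groups are modules over the mapping class group $\Pi=\pi_0\Diff_\partial(N)$ rather than over $\Gamma$. By \cite{Kreck}, the kernel $\pi_0\Tor_g$ of $\Pi\to\Gamma$ is finite unless $d\equiv3$ modulo $4$. If it is finite, put $\Pi_0=\Pi$. If $d\equiv3$, the homotopy classes of oriented framings of $N$ form a torsor under $\Hom(H_\ZZ,\pi_d\SO(2d))$, and $\pi_0\Tor_g$ acts on it through a homomorphism to this group with finite kernel and cokernel. In that case choose a framing of $N'$, restrict it to $N$, and let $\Pi_0$ and $\Pi_0'$ be the stabilizers. In both cases $\Pi_0$ maps to $\Pi'_0$, and $\Pi_0\to\Gamma$ has finite kernel and Zariski dense image of finite index.

Now consider a finite-dimensional $\Pi$-module whose composition factors are algebraic representations of $\Gamma$. The finite kernel acts unipotently, hence trivially. Extensions of algebraic representations of the image of $\Pi_0$ are algebraic \cite[Section 2.1]{KRW}. So the action of $\Pi_0$ extends uniquely to an algebraic action of $G$. In this way an equivariant map from such a $\Pi$-module to such a $\Pi'$-module is a pair, and exact sequences remain exact.

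\subsection{The Taylor tower}
Let $N^\circ$ be $N$ with a closed $(2d-1)$-disk removed from its boundary, so that $\partial N^\circ\cong\RR^{2d-1}$. Let $C_h$ be the connected sum of $\RR^{2d-1}\times[0,1]$ with $h$ copies of $S^d\times S^d$. Gluing along one end gives $N_g^\circ=N_{g-h}^\circ\cup C_h$. For $h<g$ let $U_h\subset N_g^\circ$ be the union of $C_h$ with an open collar in $N_{g-h}^\circ$, and let $U_g=N_g^\circ$.

For an open set $U\subset N^\circ$ that contains the boundary, let $\cE(U)=\Emb_\partial(U,N^\circ)$, based at the inclusion. Isotopy extension gives homotopy fiber sequences
\begin{equation}\label{eq:weiss}
\Diff_\partial(N_{g-h})\rightarrow\Diff_\partial(N_g)\rightarrow\cE(U_h).
\end{equation}
For $h=g$ this is the Weiss fiber sequence \cite{Weiss21,Kupers}. Its fiber $\Diff_\partial(D^{2d})$ consists of diffeomorphisms supported near the deleted disk. So $\Pi$ acts trivially on its homotopy groups, and stabilization is an equivalence on fibers.

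We recall what we need from embedding calculus \cite{Weiss,GW,BdBW}; see \cite[Section 3]{KRW} for the present setting. There is a tower of polynomial approximations $T_k\cE$, with $T_0\cE\simeq*$. Since $U_h$ has handle dimension $d\leq2d-3$ relative to its boundary, the connectivity of $\cE(U_h)\to T_k\cE(U_h)$ tends to infinity with $k$. Diffeomorphisms that preserve $U_h$ act on the tower by conjugation, and the action on homotopy groups depends only on their isotopy classes. The layer $L_k\cE(U)$, the homotopy fiber of $T_k\cE(U)\to T_{k-1}\cE(U)$, is a space of sections of a fibration over the unordered configurations of $k$ points in $U$. The sections are required to be trivial near the set $\Delta\subset U^k$ where two points coincide or one lies in $\partial U$. For $k=1$ the fiber $Z_1$ is the frame bundle of $N$. For $k\geq2$ the fiber $Z_k$ is the total homotopy fiber of the cube of configuration spaces $S\mapsto\Emb(S,N)$, $S\subset\{1,\ldots,k\}$.

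The next calculation is essentially that of \cite[Section 5]{KRW2}. We repeat it in order to extract the inequalities.

\begin{lemma}\label{lem:layers}
Let $k\geq1$ and $j\geq2$, with $(k,j)\neq(1,2)$. Then $\pi_{j-1}L_k\cE(U_h)$ is abelian. Its rationalization has a finite equivariant filtration whose quotients are direct summands of finite sums of modules
$$\HH_d(U_h)^{\otimes t}\otimes H^{\otimes s},\qquad t\leq k,\quad k+2s\leq j+2.$$
\end{lemma}

\begin{proof}
Write $U=U_h$. The rational Federer spectral sequence of the section space is
\begin{equation}\label{eq:federer}
\big(\HH^p(U^k,\Delta)\otimes\pi_qZ_k\big)^{\Sigma_k}\Longrightarrow\pi_{q-p}L_k\cE(U)\otimes\QQ.
\end{equation}
The space $U^k/\Delta$ is the quotient of $(U/\partial U)^{\wedge k}$ by its fat diagonal, and $U/\partial U$ is homotopy equivalent to a wedge of $d$-spheres. Resolve the fat diagonal by the partial diagonals. A partition of $\{1,\ldots,k\}$ into $t$ blocks contributes $(U/\partial U)^{\wedge t}$ smashed with a wedge of $(k-t)$-spheres. So $\HH^p(U^k,\Delta)$ vanishes unless $p=k+t(d-1)$ with $1\leq t\leq k$, and it is then a sum of copies of $\HH^d(U,\partial U)^{\otimes t}\cong\HH_d(U)^{\otimes t}$. This description is natural in the based space $U/\partial U$.

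Let $k\geq2$. Forgetting the last point identifies $Z_k$ with the total fiber of the cube
$$S\mapsto N\setminus S\simeq N\vee\textstyle\bigvee_SS^{2d-1},\qquad S\subset\{1,\ldots,k-1\}.$$
We place the points in a collar on which the diffeomorphisms are the identity. By the Hilton--Milnor theorem, $Z_k$ is $(k-1)(2d-2)$-connected. Moreover, in the free graded Lie algebra on $H$ in degree $d-1$ and $k-1$ invariant letters in degree $2d-2$, the subspace $\pi_{*+1}Z_k\otimes\QQ$ is spanned by the words that contain all the invariant letters. Words with $s$ letters from $H$ and $u\geq k-1$ invariant letters form a summand of a sum of copies of $H^{\otimes s}$, and they have $q=1+(s+2u)(d-1)$. With $j=q-p+1$ we find
$$j=2-k+(d-1)(s+2u-t)\geq2-k+2(s+k-2)=k+2s-2.$$
All these degrees are congruent modulo $d-1\geq2$, so \eqref{eq:federer} collapses. The base has relative homotopy dimension $\leq kd$. By Freudenthal's theorem, fiberwise stabilization is therefore a $(4(k-1)(d-1)+1-kd)$-connected map from $L_k\cE(U)$ to an infinite loop space. This number is at least $3$, so the fundamental group is abelian.

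For $k=1$ we have $p=d$ and $t=1$. Since $N$ is parallelizable, $\pi_qZ_1$ is an extension of $\pi_qN$ by $\pi_q\OO(2d)$. The latter contributes terms with $s=0$. The former contributes Lie words of length $s\geq1$ in $H$, with $j=1+(s-1)(d-1)\geq2s-1$.
\end{proof}

\begin{lemma}\label{lem:towerstab}
The stabilization map $\cE(N^\circ)\to\cE'(N'^\circ)$ extends, up to natural equivalence, to an equivariant map of towers. For the induced maps on layers, the conclusion of Lemma \ref{lem:layers} holds in the category of pairs, with $H^{\otimes(t+s)}$ as the displayed modules.
\end{lemma}

\begin{proof}
Write $N'^\circ=N^\circ\cup C$ with $C=C_{g'-g}$. Extension by the identity is a natural map $\cE(U)\to\cE'(U\cup C)$. Pairwise disjoint closed subsets of $U$ that miss $\partial U$ are also such subsets of $U\cup C$. Hence the good functor $U\mapsto(T_k\cE')(U\cup C)$ is polynomial of degree $\leq k$, and it is equivalent to its own $k$th approximation. Applying $T_k$ in the variable $U$ now gives the map of towers.

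To identify it on layers, consider the fiber sequence
$$\Phi(U)\rightarrow(L_k\cE')(U\cup C)\rightarrow\Psi(U),$$
where the second map restricts a section to the configurations that meet $C$. Such a configuration has at most $k-1$ points in $U\setminus\partial U$, so it misses one of any $k$ disjoint closed subsets there. Hence $\Psi$ is polynomial of degree $<k$. The fiber $\Phi$ is the homogeneous functor of degree $k$ given by sections with fiber $Z'_k$ over the configurations in $U$. Since $T_{k-1}L_k\cE$ is contractible, our map lifts canonically to a map $L_k\cE\to\Phi$ of homogeneous functors. Weiss's classification \cite[Sections 8 and 10]{Weiss} is natural in the functor, so this lift is induced by a map of fibrations. One finds the map on fibers by taking $U$ to be the disjoint union of a collar and $k$ balls. It is the map $Z_k\to Z'_k$ induced by $N^\circ\subset N'^\circ$.

So the map on layers first applies $Z_k\to Z'_k$ and then extends by the trivial section. On the second factor in \eqref{eq:federer} it is induced by $H\subset H'$. On the first factor it is induced by the collapse map $N'^\circ/\partial N'^\circ\to N'^\circ/C=N^\circ/\partial N^\circ$, whose effect on $\HH^d$ is Poincar\'e dual to $H\subset H'$. Both maps commute with $\Sigma_k$.
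\end{proof}

\subsection{Homotopy groups of Torelli spaces}
Let $A_j$ be the pair $\pi_j(B\Tor_g)\otimes\QQ\to\pi_j(B\Tor_{g'})\otimes\QQ$. For $j=1$ we mean the rationalizations of nilpotent groups, which are abelian here.

\begin{proposition}\label{prop:homotopy}
For $1\leq j\leq m$ the following hold.
\begin{enumerate}
\item[(a)] $A_j$ and $A'_j$ have size $\leq j+2$, and size $\leq 1$ if $j\leq2$.
\item[(b)] $[A_j]_\lambda$ is bijective if $j+|\lambda|\leq\beta-3$.
\item[(c)] $A'_j$ has size $\leq j$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $j\leq2$ we claim that $A_j$ is the pair $H$ if $4$ divides $d+j$, and zero otherwise. This implies (a)--(c) by Lemma \ref{lem:pairs}. For $j=1$ the claim is in \cite{Kreck}. For $j=2$ we pass to block diffeomorphisms. The space $\tDiff_\partial(D^{2d})/\Diff_\partial(D^{2d})$ has finite $\pi_1$ and $\pi_2$ by \cite[Theorem A]{KRW2} and \cite{Kupers}. Its map to $\tDiff_\partial(N)/\Diff_\partial(N)$ is $(2d-4)$-connected by Morlet's lemma of disjunction, see \cite[Section 4]{BM} or \cite{RW}. So $A_2=\pi_2B\tDiff_\partial(N)\otimes\QQ$. By \cite[Section 3]{BM} there is a natural sequence
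$$\pi_2\aut_\partial(N)\rightarrow H\otimes\pi_{d+2}(B\OO)\rightarrow\pi_2B\tDiff_\partial(N)\rightarrow\pi_1\aut_\partial(N)$$
that is rationally defined and exact. By \cite[Section 2]{BM}, the rational homotopy groups of the monoid $\aut_\partial(N)$ of homotopy self-equivalences lie in degrees divisible by $d-1$. So the last term is rationally zero. The first is rationally zero unless $d=3$, and in that case the second term vanishes. This proves the claim.

Let $j\geq3$, so that $A_j=\pi_{j-1}\Diff_\partial(N)\otimes\QQ$. The modules in Lemma \ref{lem:layers} have $t+s\leq j+2$. The exact sequences of the tower and of \eqref{eq:weiss} with $h=g$ therefore show that all composition factors are algebraic, and they give (a).

For (b), put $J=\beta-2-|\lambda|$. By Lemmas \ref{lem:pairs}(i) and \ref{lem:towerstab}, the functor $[-]_\lambda$ gives a bijection on the rationalized $\pi_{i-1}$ of each layer for $2\leq i\leq J$, where we omit $\pi_1$ of the first layer. The five lemma shows by induction on $k$ that on $\pi_{i-1}T_k\otimes\QQ$ it gives a bijection for $3\leq i<J$ and a surjection for $3\leq i\leq J$. This induction uses neither $\pi_0$ of a layer nor $\pi_1T_k$. We pass to the limit and apply the five lemma once more, to \eqref{eq:weiss} with $h=g$. This gives (b).

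For (c), we use \eqref{eq:weiss} in genus $g'$ with $h=1$. Let $\iota$ be a diffeomorphism supported in $C_1$ that acts by $-1$ on $\langle e_{g'},f_{g'}\rangle$. It commutes with $\Diff_\partial(N_{g'-1})$. Hence the generalized $(-1)$-eigenspace of $\iota$ on $A'_j$ injects into $\pi_{j-1}\cE'(U_1)\otimes\QQ$, as a module over $\pi_0\Diff_\partial(N_{g'-1})$. This group acts trivially on $\HH_d(U_1)$. So by Lemma \ref{lem:layers}, the composition factors of the eigenspace are representations of $G_{g'-1}$ of size $\leq\frac12(j+1)$.

Suppose that $V'_\lambda$ occurs in $A'_j$, with $n=|\lambda|\geq1$. By (a) we have $n<g'$. The Young symmetrizer applied to $e_1\otimes\ldots\otimes e_{n-1}\otimes e_{g'}$ is a non-zero vector of $V'_\lambda$ on which $\iota$ acts by $-1$. Its weight for the torus of $G_{g'-1}$ is $\epsilon_1+\ldots+\epsilon_{n-1}$, which does not occur in representations of size $<n-1$. So $n\leq\frac12(j+3)\leq j$.
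\end{proof}

\subsection{Homological stability of the coinvariants}

\begin{lemma}\label{lem:tensor}
Let $q=j_1+\ldots+j_t$, with all $j_i\geq1$. Then $[A_{j_1}\otimes\ldots\otimes A_{j_t}]$ is bijective if $q<m$ and surjective if $q=m$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:pairs}(ii) it is enough to prove this for each of the maps
\begin{equation}\label{eq:piece}
[V_{\lambda^1}\otimes\ldots\otimes V_{\lambda^t}]\otimes[A_{j_1}]_{\lambda^1}\otimes\ldots\otimes[A_{j_t}]_{\lambda^t}.
\end{equation}
We may assume that the source or the target is non-zero. Then, in one of the two genera, each $V_{\lambda^i}$ occurs in the tensor product of the others, so
\begin{equation}\label{eq:triangle}
|\lambda^i|\leq\textstyle\sum_{l\neq i}|\lambda^l|.
\end{equation}

We claim that \eqref{eq:piece} is bijective if $|\lambda^l|\leq j_l$ for all $l$ with at most one exception. Suppose that the inequality holds for all $l\neq i$. Then \eqref{eq:triangle} gives $j_i+|\lambda^i|\leq q\leq\beta-3$, so $[A_{j_i}]_{\lambda^i}$ is bijective by Proposition \ref{prop:homotopy}(b). Its target is therefore non-zero, and (c) shows that $|\lambda^i|\leq j_i$ as well. Now the same argument applies to every index. Finally $\sum|\lambda^l|\leq q\leq\beta$, so the first factor is bijective by Lemma \ref{lem:pairs}(i). This proves the claim.

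If the target of \eqref{eq:piece} is non-zero, then the claim applies by (c). This proves surjectivity. Suppose that the source is non-zero and that $q<m$. If $2j_l+5\leq\beta$, then (a) gives $j_l+|\lambda^l|\leq\beta-3$, and (b) and (c) give $|\lambda^l|\leq j_l$. Since $\beta$ is odd, any other index has $2j_l\geq\beta-3\geq m$. There is at most one such index, because $q<m$. So the claim applies again.
\end{proof}

We shall use an elementary comparison principle twice. Suppose that a map of homological spectral sequences, convergent with finite filtrations, is bijective in total degrees $<m$ and surjective in total degree $m$ on some page. Then the same holds on all later pages and on the abutments.

\begin{proof}[Proof of Theorem \ref{thm:torelli}]
Since $B\Tor_g$ is nilpotent and of finite type, its Sullivan minimal model is generated by the dual of $A_*$ \cite{Sullivan}. Filtering by word length and dualizing gives a spectral sequence from the free graded commutative algebra on $A_*$ to $\HH_*(B\Tor_g)$. It is natural for based maps, in particular for stabilization and for conjugation by diffeomorphisms. So it is a spectral sequence of pairs. In total degree $q$ its first page is a direct summand of a sum of pairs $A_{j_1}\otimes\ldots\otimes A_{j_t}$ with $\sum j_i=q$. By Proposition \ref{prop:homotopy}(a), each $A_j$ has size $\leq2j$, which proves the first statement. For the second, apply the exact functor $[-]$ and use Lemma \ref{lem:tensor} and the comparison principle.
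\end{proof}

\section{Homological stability for $B\Diff_D(M_g)$}\label{sec:4}

It remains to insert Theorems \ref{thm:arith} and \ref{thm:torelli} into the Serre spectral sequence of \eqref{eq:fib},
$$E^2_{p,q}(g)=\HH_p(\Gamma_g;\HH_q(B\Tor_g))\Longrightarrow\HH_{p+q}(B\Diff_D(M_g)).$$
Homology still has rational coefficients. We put $m=m(g)$ and fix $g'\geq m(g+1)+3$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $p+q\leq m$, and let $V$ be a non-trivial constituent of $\HH_q(B\Tor_g)$. Then $q\geq1$, so $p<m$. If $V$ is exceptional, then $2q\geq2g-2$ by Theorem \ref{thm:torelli}, and so $p\leq g+1<2g-3$. Since $V$ is self-dual, Theorem \ref{thm:arith}(i) shows that $\HH_p(\Gamma_g;V)=0$ in all cases. Thus
$$E^2_{p,q}(g)\cong\HH_p(\Gamma_g)\otimes\HH_q(B\Tor_g)_{G_g},\qquad p+q\leq m.$$
The same holds in genus $g'$, because $m<2g'-3$. By Theorems \ref{thm:arith}(ii) and \ref{thm:torelli}, the map $E^2(g)\to E^2(g')$ is bijective in total degrees $<m$ and surjective in total degree $m$. So
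$$\HH_k(B\Diff_D(M_g))\rightarrow\HH_k(B\Diff_D(M_{g'}))$$
is bijective for $k<m$ and surjective for $k=m$.

The corresponding map from genus $g+1$ is bijective for $k<m(g+1)=m+2$. This proves the theorem for $k\leq m$. As $g'$ can be arbitrarily large, it also shows that $\HH_{m+1}(B\Diff_D(M_{g+1}))$ is the stable homology group. That group vanishes by Theorem \ref{thm:GRW}, because $m+1$ is odd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
By Theorem \ref{thm:arith}(iii), some class $x\neq0$ in $E^2_{m,0}(g)$ maps to zero in $E^2_{m,0}(g')$. On every page the map of spectral sequences is injective in total degree $m-1$, so all differentials vanish on $x$. Hence $E^\infty(g)\to E^\infty(g')$ is surjective but not injective in total degree $m$. It follows that
$$\dim\HH_m(B\Diff_D(M_g))>\dim\HH_m(B\Diff_D(M_{g'}))=\dim\HH_m(B\Diff_D(M_{g+1})).\qedhere$$
\end{proof}

We close with the limits of these results. Let $d\geq4$ be even. The Hirzebruch class $L_{d/2+1}$ involves $p_{d/2+1}$ with a non-zero coefficient, so by Theorem \ref{thm:GRW} its fiber integral is a non-zero stable class of degree $4$. By the family signature theorem \cite{Atiyah}, this class is pulled back from $\HH^4(\Gamma_g;\QQ)$. The action on $\Lambda^2\ZZ^4$ is a homomorphism $\SL_4(\ZZ)\to\OO_{3,3}(\ZZ)$ with finite kernel and image of finite index, and $\HH^4(\SL_4(\ZZ);\QQ)=0$ \cite{LeeSzczarba}. So the class vanishes in genus $3$, although $4<m(3)$. Theorem \ref{thm:main} therefore cannot hold for all $g\geq3$. We have not decided whether it holds for $4\leq g\leq7$, nor whether its range is exact for the finitely many genera omitted from Theorem \ref{thm:sharp}. Finally, the method gives no information about torsion, so it does not improve the integral ranges of \cite{GRW18,Sierra}.

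\end{document}
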